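\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Instability for the 2D DKG system]{Instability of the vacuum for the 2D Dirac--Klein-Gordon system with a massless scalar field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On the $(1+2)$ dimensional Minkowski spacetime, the Dirac--Klein-Gordon system with a massive spinor and a massless scalar field has global smooth solutions, but the stability of the zero solution has been open. We prove that it is unstable. For compactly supported data of size $\eps$, without symmetry, we show that the solution is governed by an aggregation equation on the hyperbolic plane, in the slow time $\eps^2\log\sqrt{t^2-|x|^2}$. As a result, the linear decay bound and the uniform bound on the vector field energy both fail for generic data. Positive energy waves collapse at a time $\exp((s_*+o(1))\eps^{-2})$, with $s_*$ explicit. Negative energy waves accelerate, and there are arbitrarily small data whose energy norm grows to order one.

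The main difficulty is that the scalar field does not decay, and so changes the phase of the spinor at leading order. We overcome it by using the nonlinear phase as the time coordinate.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The model problem}
The Dirac--Klein-Gordon system couples a spinor $\psi:\R^{1+2}\to\mathbb C^2$ of mass $M$ to a real field $\phi$ of mass $m$. With the scalar Yukawa coupling it reads
\begin{equation}\label{eq:general}
-i\gamma^\mu\partial_\mu\psi+M\psi=\phi\psi,\qquad -\Box\phi+m^2\phi=\psi^*\gamma^0\psi .
\end{equation}
Here $-\Box=\partial_t^2-\Delta_x$, and we represent the Dirac matrices by
\[
\beta=\gamma^0=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
\alpha^1=\gamma^0\gamma^1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
\alpha^2=\gamma^0\gamma^2=\begin{pmatrix}0&-i\\i&0\end{pmatrix}.
\]
Gr\"unrock and Pecher \cite{GP} proved that, for all masses and all $r\ge0$, data in $H^r\times H^{r+1/2}\times H^{r-1/2}$ give a global solution which stays in that space. The remaining question is how solutions behave for large times.

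In three dimensions, Dong, Li and Yuan \cite{DLY} obtained linear decay rates and uniform energy bounds for small solutions in several cases with $m=0$. They presented this as a step towards asymptotic stability in two dimensions, where the situation is as follows.

\smallskip
$\bullet$ \textbf{Case I}: $(m,M)=(1,1)$. Small localized solutions are asymptotically stable; see \cite{ST,OTT,ISS}.

$\bullet$ \textbf{Case II}: $(m,M)=(1,0)$. Small localized solutions decay at the linear rates and scatter; see \cite{DW,DLMY,Zhang}.

$\bullet$ \textbf{Case III}: $(m,M)=(0,0)$. We do not study this case.

$\bullet$ \textbf{Case IV}: $(m,M)=(0,1)$. Dong and Wyatt \cite[\S1.2]{DW} list both asymptotic stability and stability as open.

\smallskip
We answer both questions of Case IV in the negative, and we identify the mechanism. Thus we consider
\begin{equation}\label{eq:DKG}
\left\{\begin{aligned}
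&-i\gamma^\mu\partial_\mu\psi+\psi=\phi\psi,\qquad -\Box\phi=\psi^*\gamma^0\psi,\\
&(\psi,\phi,\partial_t\phi)_{|t=2}=\eps(\psi_0,\phi_0,\phi_1),
\end{aligned}\right.
\end{equation}
where $(\psi_0,\phi_0,\phi_1)$ is fixed, smooth and supported in $\{|x|\le1\}$, and $\eps>0$ is small.

\subsection{Main results}
Inside the light cone we write
\[
\tau=\sqrt{t^2-|x|^2},\qquad y=(y^0,\by)=(t,x)/\tau\in\Hy ,
\]
where $\Hy$ is the unit hyperboloid with its hyperbolic metric. Let $\Delta$ be its Laplacian and $G=(-\Delta)^{-1}$, which is bounded on $L^2(\Hy)$. We measure the spinor by the Lorentz invariant densities
\[
\varrho=\tau^2\,\psi^*\gamma^0\psi,\qquad J=\tau\,\psi^*(t-\alpha\cdot x)\psi .
\]
They satisfy $|\varrho|\le\tau^2|\psi|^2\le2y^0J$. For free waves both are bounded, which expresses the $t^{-1}$ decay.

Let $\Pi_\pm(\zeta)=\frac12\big(1\pm\langle\zeta\rangle^{-1}(\alpha\cdot\zeta+\beta)\big)$ and $\widehat\psi_0(\zeta)=\int e^{-ix\cdot\zeta}\psi_0\dd x$. The velocity distributions of the positive and negative energy parts of the free wave, and their difference, are
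\begin{equation}\label{eq:mu0}
\mu_\pm^0(y)=\frac{y^0}{4\pi^2}\big|\Pi_\pm(\pm\by)\widehat\psi_0(\pm\by)\big|^2,\qquad n^0=\mu_+^0-\mu_-^0 .
\end{equation}
We set $s_*=1/\max n^0$ if $n^0$ is positive somewhere, and $s_*=\infty$ otherwise. The effective system is the aggregation equation on $\Hy$,
\begin{equation}\label{eq:agg}
\partial_s\mu_\pm+\dv(\mu_\pm\nabla Gn)=0,\qquad n=\mu_+-\mu_-,\qquad \mu_\pm|_{s=0}=\mu_\pm^0 .
\end{equation}
Along its characteristics, $\mu_\pm=\mu_\pm^0/(1-sn^0)$.

Our first result describes all small solutions, with no symmetry assumption.

\begin{theorem}\label{thm:eff}
The system \eqref{eq:agg} has a unique solution which is continuous on $[0,s_*)$ with values in every $H^k(\Hy)$. Let $0<s_0<s_*$ and let $\eps$ be small enough. Then the solution of \eqref{eq:DKG} satisfies $J\lesssim\eps^2$ for $2\le\tau\le\exp(s_0\eps^{-2})$. Moreover, for $3\log^2\eps\le\log\tau\le s_0\eps^{-2}$ and $s=\eps^2\log\tau$, we have, uniformly in $y\in\Hy$,
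\begin{equation}\label{eq:conv}
\Big|\frac J{\eps^2}-(\mu_++\mu_-)(s,y)\Big|+\Big|\frac\varrho{\eps^2}-n(s,y)\Big|+\Big|\frac\phi{\eps^2}-Gn(s,y)\Big|\lesssim\eps^{1/2}.
\end{equation}
\end{theorem}

It follows that the two types of estimates proved in \cite{DLY} fail in two dimensions, for an open and dense set of data.

\begin{corollary}\label{cor:fail}
Assume that $n^0\not\equiv0$, and let $H_a=t\partial_a+x_a\partial_t$.
\begin{enumerate}
\item[(i)] We have $\eps^{-1}\sup_{t,x}t|\psi(t,x)|\to\infty$ as $\eps\to0$.
\item[(ii)] For $s_0<s_*$ and small $\eps$, we have
\[
\sum_{a=1,2}\|H_a\psi(t)\|_{L^2_x}\gtrsim\eps^3t\qquad\text{for }4\log^2\eps\le\log t\le s_0\eps^{-2}.
\]
\end{enumerate}
\end{corollary}

We call the data \emph{equivariant} if $\phi_0,\phi_1$ are radial and, in polar coordinates, $\psi_0=(g_1(r)e^{ij\vartheta},g_2(r)e^{i(j+1)\vartheta})$ for some $j\in\mathbb Z$. Then $\phi$ stays radial, by uniqueness. Our second result concerns the collapse, and determines its time.

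\begin{theorem}\label{thm:collapse}
Assume that $s_*<\infty$. There is $c_0>0$, independent of $\eps$, with the following property. Put $r_\eps=\eps^{2-c_0}$ for general data and $r_\eps=c_0$ for equivariant data. Then, for small $\eps$, the time
\[
\tau_\eps=\inf\Big\{\tau\ge2:\ \max_{y\in\Hy}\varrho(\tau,y)\ge r_\eps\Big\}
\]
is finite, and
\[
\lim_{\eps\to0}\eps^2\log\tau_\eps=s_* .
\]
In particular, for equivariant data, $\sup_{t,x}t|\psi|\ge\sqrt{c_0}$ for all small $\eps$.
\end{theorem}

Our third result is the instability in the energy space.

\begin{theorem}\label{thm:energy}
Let $\psi_0=(0,g)$ with $g\not\equiv0$ real and radial, and let $\phi_0=\phi_1=0$. There is $c_0>0$ such that, for small $\eps$,
\[
\sup_{2\le t\le T}\|\psi(t)\|_{H^{1/2}_x}^2\ge c_0\,\eps^4\log T\qquad\text{for }2\le T\le\exp(\eps^{-4}).
\]
In particular, $\sup_t\|\psi(t)\|^2_{H^{1/2}_x}\ge c_0$, although the data tend to zero in $C_c^\infty$.
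\end{theorem}

\begin{remark}
Since $\|\psi(t)\|_{L^2}\approx\eps$, interpolation gives $\sup_t\|\psi(t)\|_{H^r}\gtrsim\eps^{1-2r}$ for every $r\ge\frac12$ in Theorem \ref{thm:energy}.
\end{remark}

\begin{remark}\label{rem:ex}
Let $g$ be real. For $\psi_0=(g,0)$ we have $n^0=|\widehat g(\by)|^2/4\pi^2$. If also $g\ge0$, then $s_*=4\pi^2/(\int g)^2$. For $\psi_0=(0,g)$, the function $n^0$ has the opposite sign. In both cases $\mu_+^0+\mu_-^0=y^0|n^0|$.
\end{remark}

\begin{remark}
A condition such as $n^0\not\equiv0$ is needed, because for the Majorana type data of \cite{CG} the source $\psi^*\gamma^0\psi$ vanishes identically. We do not describe the solution after the collapse, and we do not prove that a single solution is unbounded as $t\to\infty$.
\end{remark}

\subsection{Brief discussion on related results}
The closest work is that of Borges \cite{Borges} on the same masses and coupling in three dimensions, a case left open in \cite{DLY}; see also \cite{IP} for a scalar model. There the scalar field is also determined by a signed density, through an elliptic equation on hyperbolic space. However, it decays like $t^{-1}$ and only produces a logarithmic phase, so the spinor keeps its linear decay rate along timelike rays. In two dimensions the phase correction is linear in $t$, and the velocity distribution itself evolves.

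Theorem \ref{thm:collapse} resembles the sharp lifespan results of John and H\"ormander \cite{Hor}, except that the solution remains smooth and it is the decay which breaks down. For the Euclidean aggregation equation, the blow-up time $1/\max n^0$ is well known; see \cite{BLL}.

\subsection{Key strategies and novelties}
We use hyperboloids, as in \cite{Kl,Hor,LM}. The source $\psi^*\gamma^0\psi$ has size $\eps^2\tau^{-2}$, so $\phi$ has size $\eps^2$ and does not decay. Each Lorentz boost applied to $\psi$ then costs a factor $\eps^2\tau$, which rules out the usual vector field method. Three points allow us to get around this.

First, we replace $\tau$ by the exact solution $e^\theta$ of the eikonal equation for the mass $1-\phi$. In the new time $\theta$, the large term of the Dirac equation is constant on each leaf, and so commutes with tangential derivatives. Putting the whole potential into the phase is an idea of Grenier \cite{Gr}, used for the Schr\"odinger--Poisson system in \cite{AC}. Making the phase a coordinate lets us treat both signs of the energy together, with the normal form method of \cite{Sh}.

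Second, this change of variables seems to lose a derivative. We recover it from the Raychaudhuri equation for the mean curvature of the leaves and elliptic regularity, as is customary in general relativity. The same equation gives the Riccati law $\cD\nu\approx\nu^2$ for the signed density.

Third, the instabilities occur beyond the range of Theorem \ref{thm:eff}, where high norms are large. We bound all their growth by $\sup J$, in the manner of \cite{BKM}. This needs a pointwise bound on $\partial\phi$ with no loss of derivatives, which we get from a version on $\Hy$ of the decomposition of Glassey and Strauss \cite{GS}.

\subsection{Organization}
Section \ref{S:pre} contains the notation, the foliation and the basic estimates. In Section \ref{S:eff} we set up a bootstrap argument and prove Theorem \ref{thm:eff} and Corollary \ref{cor:fail}. In Section \ref{S:inst} we use the same argument to prove Theorems \ref{thm:collapse} and \ref{thm:energy}.

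\section{Preliminaries}\label{S:pre}

\subsection{Notations and conventions}
Implicit constants may depend on the profile $(\psi_0,\phi_0,\phi_1)$, but never on $\eps$. The solution is smooth and supported in $\{|x|\le t-1\}$, where $t\le\tau^2$. We put $\sigma=\log\tau$ and $\theta_0=\log2$. The hyperboloid $\sigma=\theta_0$ meets the support only where $t\le5/2$.

We use the half-plane coordinates $z_1>0$, $z_2\in\R$ on $\Hy$, defined by $y^0-y^1=1/z_1$ and $y^2=z_2/z_1$. The frame $e_j=z_1\partial_{z_j}$ is orthonormal, with
\[
[e_1,e_2]=e_2,\qquad \Delta=e_1^2+e_2^2-e_1 .
\]
Tensors are written in this frame, and repeated indices are summed. The norms $H^k$ and $W^{k,\infty}$ on $\Hy$ are defined with products $e^I$ of the $e_j$. The area of $\{y^0\le r\}$ is $2\pi(r-1)$.

The spin lift of the Lorentz frame $(y,e_1y,e_2y)$ is
\[
\Lambda=\Big(1+\frac{z_2}2(\alpha^2+i\beta)\Big)\exp\Big(\frac12\alpha^1\log z_1\Big)\in SU(1,1).
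\]
It satisfies $\Lambda^*\beta\Lambda=\beta$, $\Lambda\Lambda^*=y^0+\alpha\cdot\by$, $\Lambda^{-1}e_1\Lambda=\frac12\alpha^1$ and $\Lambda^{-1}e_2\Lambda=\frac12(\alpha^2+i\beta)$. Writing $\psi=\tau^{-1}\Lambda\chi$, we find $\varrho=\chi^*\beta\chi$ and $J=|\chi|^2$, and \eqref{eq:DKG} becomes
\begin{equation}\label{eq:hyp}
\partial_\sigma\chi+D\chi+ie^\sigma(1-\phi)\beta\chi=0,\qquad(\partial_\sigma^2+\partial_\sigma-\Delta)\phi=\varrho,
\end{equation}
where $D=\alpha^1(e_1-\frac12)+\alpha^2e_2$. The operator $D$ is skew-adjoint and anticommutes with $\beta$, and $D^2=\Delta+\frac14+i\beta e_2$.

\subsection{Basic estimates}
Since $\Hy$ has bounded geometry, the Sobolev, interpolation and elliptic estimates hold as on $\R^2$. In addition, $\|\nabla F\|_{L^2}^2\ge\frac14\|F\|_{L^2}^2$. Hence
\[
\|F\|_{H^{k+2}}\approx\|\Delta F\|_{H^k},\qquad \|F\|_{H^k}\approx\|(1-D^2)^{k/2}F\|_{L^2}\quad(k\text{ even}).
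\]
We use Moser's estimates for compositions and for products,
\begin{equation}\label{eq:moser}
\|e^IF_1\,e^{I'}F_2\|_{L^2}\lesssim\|F_1\|_{L^\infty}\|F_2\|_{H^k}+\|F_1\|_{H^k}\|F_2\|_{L^\infty},\qquad|I|+|I'|\le k .
\end{equation}
Let $k$ be even and let $\mathcal L$ be $\Delta^{k/2}$ or $(1-D^2)^{k/2}$. Its principal part is scalar, so \eqref{eq:moser} gives, for any matrix valued $b$,
\begin{equation}\label{eq:comm}
\|[\mathcal L,be_j]F\|_{L^2}\lesssim\|b\|_{W^{1,\infty}}\|F\|_{H^k}+\|b\|_{H^{k+1}}\|F\|_{L^\infty}.
\end{equation}
Finally, suppose that $\|F\|_{L^\infty}+\|\Delta F\|_{L^\infty}\le A$. Then
\begin{equation}\label{eq:log}
\|F\|_{W^{2,\infty}}\lesssim A\log\big(e+\|F\|_{H^4}/A\big),\qquad\text{and}\qquad\|F\|_{W^{2,\infty}}\lesssim A\ \text{ if $F$ is radial}.
\end{equation}
The first bound is the logarithmic inequality of \cite{BKM}, applied on unit balls. For the second, let $r$ be the distance to the center. Integrating $(\sinh r\,F_r)_r=\sinh r\,\Delta F$ gives $|\coth r\,F_r|\le A$, and then $|F_{rr}|\le2A$.

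\subsection{The foliation}
Regard $\phi$ as a function of $(\sigma,y)$. We define $f(\theta,y)$ by the Hamilton--Jacobi equation
\begin{equation}\label{eq:HJ}
\partial_\theta f=N/\Gamma-1,\qquad f(\theta_0,\cdot)=0,
\end{equation}
where
\[
u(\theta,y)=\phi(\theta+f,y),\quad v=\nabla f,\quad\Gamma=(1-|v|^2)^{-1/2},\quad N=\frac{e^{-f}}{1-u}.
\]
We collect the small quantities in
\[
p=(f,\nabla f,\nabla^2f,u,\nabla u,\partial_\theta u).
\]
By the method of characteristics, $f$ exists, is smooth and has compact support in $y$, as long as $\|p\|_{L^\infty}$ stays small. It is radial if $\phi$ is.

The leaves $\{\sigma=\theta+f(\theta,y)\}$ are spacelike, and $(\theta,y)$ are coordinates on the region which they sweep out. The chain rule gives
\begin{equation}\label{eq:chain}
\partial_\sigma=\Gamma N^{-1}\partial_\theta,\qquad e_j|_{\sigma}=e_j-v_j\partial_\sigma ,
\end{equation}
where $e_j|_\sigma$ acts at fixed $\sigma$. From now on, except in \S\ref{SS:wave}, the operators $e_j,\nabla,\Delta,D$ act at fixed $\theta$. Equation \eqref{eq:HJ} is the eikonal equation $(\partial_te^\theta)^2-|\nabla_xe^\theta|^2=(1-\phi)^2$. We set
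\begin{gather*}
w=N\Gamma v,\qquad\cD=\partial_\theta+w\cdot\nabla=N\Gamma(\partial_\sigma+v_je_j|_\sigma),\qquad h^{ij}=\delta^{ij}+\Gamma^2v_iv_j,\\
\kappa=\dv(\Gamma v)=\Gamma h^{ij}\nabla_i\nabla_jf,\qquad\Theta=\kappa-e^f\cD u .
\end{gather*}

The symbol $O_j$ denotes a smooth function of $p$ which vanishes to order $j$ at $p=0$. Thus
\[
\|O_j\|_{L^\infty}\lesssim\|p\|_{L^\infty}^j,\qquad\|O_j\|_{H^k}\lesssim\|p\|_{L^\infty}^{j-1}\|p\|_{H^k}.
\]
By \eqref{eq:HJ}, all first derivatives of $f,v,u,N,w,h$ are $O_1$. Also,
\begin{equation}\label{eq:simple}
\partial_\theta f+f=u+O_2,\qquad\Delta f=\Theta+\partial_\theta u+O_2 .
\end{equation}

Let $B=(\Gamma(1+\alpha\cdot v))^{1/2}$. This is a Hermitian matrix with $B\beta B=\beta$ and $B^{-2}=\Gamma(1-\alpha\cdot v)$. We define $\xi=(\xi_1,\xi_2)$ by $\chi=B\xi$, so that $\varrho=|\xi_1|^2-|\xi_2|^2$. The charge through a leaf is $\int\Gamma^{-1}|\xi|^2\dd y$. It is conserved, and so $\|\xi\|_{L^2}\lesssim\eps$.

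\begin{lemma}\label{le:eqs}
The following equations hold:
\begin{align}
&\partial_\theta\xi+\cA\xi+ie^\theta\beta\xi=0,\qquad\cA=NBDB+B^{-1}(\partial_\theta B),\label{eq:xi}\\
&\cD^2u+\cD u-N^2h^{ij}\nabla_i\nabla_ju=N^2\varrho+O_2,\label{eq:u}\\
&\cD\Theta+\Theta=-(1+O_1)\varrho+O_2.\label{eq:Ray}
\end{align}
The diagonal part of $\cA$ is $\cA_d=w\cdot\nabla+C_d$, where $C_d+C_d^*=N\kappa\,I_2$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} The spinor. By \eqref{eq:chain} and $Ne^\sigma(1-u)=e^\theta$, the first equation of \eqref{eq:hyp} reads $B^{-2}\partial_\theta\chi+ND\chi+ie^\theta\beta\chi=0$. Multiplying by $B$ gives \eqref{eq:xi}.

Write $B=b_0+\alpha\cdot b$, with $b_0^2-|b|^2=1$ and $2b_0b=\Gamma v$. The diagonal part of $B\alpha^jB$ is $\Gamma v_jI_2$. The diagonal part of $B^{-1}(\partial_\theta B)+(\partial_\theta B)B^{-1}$ is $\partial_\theta(b_0^2-|b|^2)=0$. Since $BDB$ is skew-adjoint, we get $\cA_d+\cA_d^*=-\Gamma v\cdot\nabla N$. Hence $C_d+C_d^*=\dv w-\Gamma v\cdot\nabla N=N\kappa$.

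\smallskip
\textbf{Step 2.} The scalar field. Since $N^{-1}\cD=\Gamma^{-1}\partial_\sigma+\Gamma v\cdot\nabla$, the operators
\[
\partial_\sigma^2-\sum_j(e_j-v_j\partial_\sigma)^2\qquad\text{and}\qquad N^{-2}\cD^2-h^{ij}e_ie_j
\]
differ by a first order operator with $O_1$ coefficients. This gives \eqref{eq:u}.

\smallskip
\textbf{Step 3.} The mean curvature. The partial derivatives of $N/\Gamma$ with respect to $f$, $v$ and $u$ are $-N/\Gamma$, $-w$ and $e^fN^2/\Gamma$. We apply $\Gamma h^{ij}\nabla_i\nabla_j$ to \eqref{eq:HJ}. Commuting the three derivatives of $f$ costs a curvature term of the form $w\,\nabla f=O_2$. Therefore
\[
\cD\kappa+\kappa=e^fN^2h^{ij}\nabla_i\nabla_ju+O_2=e^f(\cD^2u+\cD u-N^2\varrho)+O_2,
\]
by \eqref{eq:u}. This is \eqref{eq:Ray}.
\end{proof}

\subsection{Energy estimates and the normal form}
Fix an even integer $k\ge6$, and put
\[
X(\theta)=\|\xi(\theta)\|_{H^k},\qquad Y(\theta)=\|p(\theta)\|_{H^k}.
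\]

\begin{lemma}\label{le:energy}
There are $\delta_0,c>0$ with the following property. As long as $\|p\|_{L^\infty}+\|\xi\|_{L^\infty}\le\delta_0$, there are quantities $\mathcal X\approx X$ and $\mathcal Y\approx Y$ such that
\begin{equation}\label{eq:energy}
\mathcal X'\lesssim\|p\|_{L^\infty}\mathcal X+\|\xi\|_{L^\infty}\mathcal Y,\qquad\mathcal Y'+c\mathcal Y\lesssim\|\xi\|_{L^\infty}\mathcal X .
\end{equation}
\end{lemma}

\begin{proof}
Note that any smooth function of $(f,v,u)$ which vanishes at the origin is $O(Y)$ in $H^{k+1}$ and $O(\|p\|_{L^\infty})$ in $W^{1,\infty}$.

\smallskip
\textbf{Step 1.} The spinor. Let $\mathcal X=\|(1-D^2)^{k/2}\xi\|_{L^2}$. The operator $D+ie^\theta\beta$ is skew-adjoint and commutes with $D^2$. Moreover $\cA-D=b^je_j+O_1$, where $b^j=NB\alpha^jB-\alpha^j$ is Hermitian and of the type just described. The first inequality, with $Y$ in place of $\mathcal Y$, follows from \eqref{eq:moser}, \eqref{eq:comm} and an integration by parts.

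\smallskip
\textbf{Step 2.} The scalar field. Let $U=\Delta^{k/2}u$ and $V=\Delta^{k/2}\cD u$. By \eqref{eq:u},
\[
\cD U=V+r_1,\qquad\cD V+V-\dv(N^2h\nabla U)=r_2 .
\]
The commutators of $\Delta^{k/2}$ with $w\cdot\nabla$ and with $\dv(N^2h-I)\nabla$, applied to $u$, contain at least one derivative of $u$. So \eqref{eq:moser} and \eqref{eq:comm} give
\[
\|r_1\|_{H^1}+\|r_2\|_{L^2}\lesssim\mathcal R:=\big(\|p\|_{L^\infty}+\|\xi\|_{L^\infty}^2\big)Y+\|\xi\|_{L^\infty}X .
\]
Consider
\begin{equation}\label{eq:E}
\mathcal E=\int_\Hy\Big(V^2+N^2h^{ij}\,e_iU\,e_jU+UV+\frac12U^2\Big)\dd y\approx\|U\|_{H^1}^2+\|V\|_{L^2}^2 .
\end{equation}
Integration by parts yields
\[
\mathcal E'=-\|V\|_{L^2}^2-\|\nabla U\|_{L^2}^2+O\big(\|p\|_{L^\infty}\mathcal E+\mathcal R\sqrt{\mathcal E}\big).
\]
By the spectral gap, $\mathcal E'+c\mathcal E\lesssim\mathcal R\sqrt{\mathcal E}$.

\smallskip
\textbf{Step 3.} Conclusion. Let $\mathcal F=\|\Delta^{k/2}\Theta\|_{L^2}^2$. From \eqref{eq:Ray} and \eqref{eq:comm} we obtain $\mathcal F'+\mathcal F\lesssim\mathcal R\sqrt{\mathcal F}$. Put $\mathcal Y=(\mathcal E+\mathcal F)^{1/2}$. By \eqref{eq:simple}, $\|f\|_{H^{k+2}}\approx\|\Delta f\|_{H^k}$ and $\cD u=\partial_\theta u+O_2$, we have
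\[
\mathcal Y\lesssim Y\lesssim\mathcal Y+\|p\|_{L^\infty}Y .
\]
Hence $\mathcal Y\approx Y$, and the first term of $\mathcal R$ is absorbed if $\delta_0$ is small.
\end{proof}

Next we remove the off-diagonal part $\cA_o=\cA-\cA_d$. Define
\[
\tilde\xi=e^{i\beta e^\theta}\xi,\qquad\eta=\tilde\xi+(2i\beta e^\theta)^{-1}e^{2i\beta e^\theta}\cA_o\tilde\xi .
\]

\begin{lemma}\label{le:nf}
Under the assumption of Lemma \ref{le:energy}, and with $P=1+X+Y$, we have
\begin{gather}
\|\partial_\theta p\|_{H^{k-1}}\lesssim P^C,\qquad\|\partial_\theta\tilde\xi\|_{H^{k-1}}\lesssim XP^C,\label{eq:dt}\\
\|\eta-\tilde\xi\|_{H^{k-1}}+\|\partial_\theta\eta+\cA_d\eta\|_{H^{k-2}}\lesssim e^{-\theta}XP^C.\label{eq:nf}
\end{gather}
Consequently, for $j=1,2$,
\begin{equation}\label{eq:dens}
\big\|\cD|\eta_j|^2+N\kappa|\eta_j|^2\big\|_{H^{k-2}}\lesssim e^{-\theta}X^2P^C .
\end{equation}
\end{lemma}

\begin{proof}
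We read $\partial_\theta\nabla^2f$ from \eqref{eq:HJ} and $\partial_\theta^2u$ from \eqref{eq:u}. Together with
\[
\partial_\theta\tilde\xi=-\cA_d\tilde\xi-e^{2i\beta e^\theta}\cA_o\tilde\xi,
\]
this proves \eqref{eq:dt}. The last identity also gives
\[
\partial_\theta\eta+\cA_d\eta=(2i\beta)^{-1}e^{2i\beta e^\theta}\partial_\theta\big(e^{-\theta}\cA_o\tilde\xi\big)+\cA_d(\eta-\tilde\xi),
\]
which proves \eqref{eq:nf}. Then \eqref{eq:dens} follows from the form of $\cA_d$.
\end{proof}

\begin{lemma}\label{le:free}
Let $\tau^{-1}\Lambda\chi^L$ be the free Dirac wave with data $\psi_0$. There is $a=(a_+,a_-)$ such that, for every $j$,
\[
\|e^{i\beta e^\sigma}\chi^L(\sigma)-a\|_{H^j}\lesssim e^{-\sigma},\qquad\text{and}\qquad|a_\pm|^2=\mu_\pm^0 .
\]
\end{lemma}

\begin{proof}
All the norms $\|(1-D^2)^j\chi^L\|_{L^2}$ are conserved. The normal form with $\cA=D$ and $\cA_d=0$ then gives the limit $a$.

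By stationary phase, for fixed $y$, we have $\Lambda\chi^L=e^{-i\tau}b_++e^{i\tau}b_-+O(\tau^{-1})$. Here $b_\pm$ equals $(2\pi)^{-1}y^0\Pi_\pm(\pm\by)\widehat\psi_0(\pm\by)$, up to a factor of modulus one. Hence $b_+=\Lambda(a_+,0)$ and $b_-=\Lambda(0,a_-)$, so that $|a_\pm|^2=\pm b_\pm^*\beta b_\pm$. We conclude with $\Pi_\pm\beta\Pi_\pm=\pm\langle\zeta\rangle^{-1}\Pi_\pm$.
\end{proof}

\subsection{Estimate for the linear wave equation}\label{SS:wave}
In this subsection we use the coordinates $(\sigma,y)$. Fix a point $(\sigma,y)$. For $j\ge0$, let $\|F\|_{(j)}$ be the spacetime $L^4\cap L^\infty$ norm of $F$ on the part of the causal past of this point where $\sigma'\ge\theta_0$ and $j\le\sigma-\sigma'\le j+1$.

\begin{lemma}\label{le:wave}
Let $(\partial_\sigma^2+\partial_\sigma-\Delta)\Phi=F$, where $\Phi$ and $F$ are smooth and vanish near $\sigma=\theta_0$. Let $Z=\partial_\sigma+v_je_j$, where $|v|\le\frac12$ and the first derivatives of $v$ are bounded. Then, at the point $(\sigma,y)$,
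\[
|\Phi|\lesssim\sum_{j\ge0}e^{-j/4}\|F\|_{(j)},\qquad|\partial_\sigma\Phi|+|\nabla\Phi|\lesssim\sum_{j\ge0}e^{-j/4}\big(\|F\|_{(j)}+\|ZF\|_{(j)}\big).
\]
\end{lemma}

\begin{proof}
Put $b=\sigma-\sigma'$ and $\Omega=\cosh b-\cosh\operatorname{dist}(y,y')$. The fundamental solution of the wave equation on $\R^{1+2}$ gives
\[
\Phi(\sigma,y)=\iint_{b>0}KF\dd\sigma'\dd y',\qquad K=\frac{e^{-b/2}}{2\pi\sqrt2}\,\Omega_+^{-1/2}.
\]
In polar coordinates around $y$, the area element is $\mathrm d\Omega\,\mathrm d\vartheta$. Hence
\begin{equation}\label{eq:K}
\|K\|_{L^1_{y'}}\lesssim b\quad(b\le1),\qquad\|K\|_{L^{4/3}_{y'}}\lesssim e^{-b/4}\quad(b\ge1).
\end{equation}
This proves the first bound.

For the second, let $\partial$ be $\partial_\sigma$ or $e_j$, and let $Z'$ be $Z$ acting on $(\sigma',y')$. The function $\cosh\operatorname{dist}(y,y')$ is, up to sign, the Minkowski product of $y$ and $y'$. So on $\{\Omega\ge0\}$ the first derivatives of $\Omega$ are $O(\sinh b)$, its second derivatives are $O(\cosh b)$, and $|Z'\Omega|\ge\frac12\sinh b$. Therefore $q=\partial\Omega/Z'\Omega$ satisfies
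\[
|q|\lesssim1,\qquad|Z'q|\lesssim\coth b .
\]
Replace $\Omega_+^{-1/2}$ by a smooth nonnegative minorant $S(\Omega)$ which vanishes near $\Omega=0$. We have $\partial[S(\Omega)]=q\,Z'[S(\Omega)]$. Integrating by parts in $Z'$ and letting $S$ tend to $\Omega_+^{-1/2}$, we obtain
\[
|\partial\Phi|\lesssim\iint_{b>0}K\big(\coth b\,|F|+|ZF|\big)\dd\sigma'\dd y' .
\]
We conclude with \eqref{eq:K}.
\end{proof}

\section{Proof of Theorem \ref{thm:eff}}\label{S:eff}

\subsection{Bootstrap assumption}
Let $\theta_1=\log^2\eps$. For each $c>0$, the number $e^{-c\theta_1}$ is smaller than any power of $\eps$ as $\eps\to0$. We put $\omega=\eps$ in general, and $\omega=\eps^2\theta_1$ if $\phi_0=\phi_1=0$.

\begin{lemma}\label{le:initial}
For small $\eps$, the foliation exists on $[\theta_0,\theta_1]$, where
\[
X\lesssim\eps,\qquad Y\lesssim\eps e^{-c\theta}+\eps^2 .
\]
Moreover, $\|\eta(\theta_1)-\eps a\|_{H^{k-2}}\lesssim\eps\omega$.
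\end{lemma}

\begin{proof}
By the local theory, at $\theta_0$ we have $Y\lesssim\eps$ and $\|\xi-\eps\chi^L\|_{H^k}\lesssim\eps^2$. If $\phi_0=\phi_1=0$, both bounds gain a factor $\eps$. While $X\lesssim\eps$, the second inequality of \eqref{eq:energy} gives the bound on $Y$, and $\int_{\theta_0}^{\theta}Y\lesssim\omega$. The first inequality gives $\mathcal X'\lesssim Y\mathcal X$, which closes the bound on $X$.

Finally, $\xi(\theta)-\eps\chi^L(\theta)$ solves the free equation with the source $(D-\cA)\xi$, which is $O(\eps Y)$ in $H^{k-2}$. We conclude with \eqref{eq:nf} and Lemma \ref{le:free}.
\end{proof}

For $\theta\ge\theta_1$, we define the nondecreasing functions
\begin{gather*}
R(\theta)=\eps^2+\sup_{[\theta_1,\theta]}\|\xi\|_{L^\infty}^2,\qquad\lambda(\theta)=\eps^2+\sup_{[\theta_1,\theta]}\|p\|_{L^\infty},\\
L(\theta)=1+\int_{\theta_1}^\theta(R+\lambda)\dd\theta' .
\end{gather*}
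We put $\ell=L$ for general data and $\ell=1$ for equivariant data. For a small constant $\delta_1>0$, the bootstrap assumption is
\begin{equation}\label{eq:boot}
R+\lambda\ell\le\delta_1,\qquad L\le\theta^{1/2},\qquad\theta\le\eps^{-4}.
\end{equation}
It holds strictly at $\theta_1$, and the foliation can be continued while it holds.

We also introduce the corrected densities
\[
m_+=e^{u-\Theta}|\eta_1|^2,\qquad m_-=e^{u-\Theta}|\eta_2|^2,\qquad\nu=m_+-m_- .
\]
By a \emph{trajectory} we mean an integral curve of $\cD$. We label it by its position $y_1\in\Hy$ at time $\theta_1$. Every point of every leaf lies on a trajectory.

\subsection{Key estimates}
The next proposition is used in the proofs of all three theorems.

\begin{proposition}\label{pro:key}
If $\delta_1$ and $\eps$ are small, then the following hold on any interval $[\theta_1,\bar\theta]$ where \eqref{eq:boot} is satisfied.
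\begin{enumerate}
\item[(i)] \emph{High norms.} We have $X\lesssim\eps e^{CL}$ and $Y\lesssim Re^{CL}$. In particular, the right-hand sides of \eqref{eq:nf} and \eqref{eq:dens} are $O(e^{-\theta/2})$.
\item[(ii)] \emph{Low norms.} We have $\lambda\lesssim R\ell$.
\item[(iii)] \emph{Riccati law.} There is a function $E$ with $|E|\lesssim R^2\ell^2$ such that
\begin{equation}\label{eq:Ric}
\cD m_\pm=(\nu+E)m_\pm+O(e^{-\theta/2}).
\end{equation}
Along a trajectory, put $I=\int_{\theta_1}^\theta E$ and $W=\exp\big(-\int_{\theta_1}^\theta(\nu+E)\big)$. Then $m_\pm=\eps^2c_\pm/W$, where
\begin{gather}
c_\pm=\mu_\pm^0(y_1)+O\big(\omega|a(y_1)|+\omega^2\big),\label{eq:c}\\
W=e^{-I}\Big(1-\eps^2\int_{\theta_1}^\theta(c_+-c_-)e^I\dd\theta'\Big).\label{eq:W}
\end{gather}
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1.} Proof of (i). Let $\bar X=\eps+\sup_{[\theta_1,\theta]}\mathcal X$. Since $Y(\theta_1)\lesssim\eps^2$, the second inequality of \eqref{eq:energy} gives $Y\lesssim\sqrt R\,\bar X$. The first one then gives $\mathcal X'\lesssim(\lambda+R)\bar X$. We conclude by Gr\"onwall's lemma, $\eps\le\sqrt R$ and $L\le\theta^{1/2}$.

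\smallskip
\textbf{Step 2.} Pointwise estimate of $u$. We claim that
\begin{equation}\label{eq:ubound}
|u|+|\partial_\theta u|+|\nabla u|\lesssim R .
\end{equation}
Let $\tilde\varrho=|\eta_1|^2-|\eta_2|^2$. We have $\|\xi\|_{L^8}^2\lesssim R^{3/4}\eps^{1/2}\le R$. So Lemmas \ref{le:nf} and \ref{le:initial} and Step 1 give, for $\theta_0\le\theta'\le\theta$,
\[
\|\tilde\varrho(\theta')\|_{L^4\cap L^\infty}+\|\cD\tilde\varrho(\theta')\|_{L^4\cap L^\infty}\lesssim R(\theta),\qquad\|(\varrho-\tilde\varrho)(\theta')\|_{L^4\cap L^\infty}\lesssim e^{-\theta'/2}.
\]
Let $\Xi(\sigma)$ be smooth, zero near $\theta_0$, and equal to one for $\sigma\ge\theta_0+1$. Then $\Xi\phi$ solves the wave equation with a source $\Xi\tilde\varrho+F^\sharp$, where $\|F^\sharp(\theta')\|_{L^4\cap L^\infty}\lesssim e^{-\theta'/2}$. For large $\theta$ we split $u=u^\flat+u^\sharp$ accordingly.

The causal past of a point on the leaf $\theta$ lies below that leaf. Also $|\sigma'-\theta'|\le\frac12$, the Jacobian $N/\Gamma$ is close to one, and $\cD=N\Gamma Z$. Hence Lemma \ref{le:wave} applies, and gives on $[\theta-1,\theta]\times\Hy$
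\[
|u^\flat|+|\partial_\theta u^\flat|+|\nabla u^\flat|\lesssim R(\theta),\qquad|u^\sharp|\lesssim e^{-\theta/4}.
\]
The second derivatives of $u$ are $O(e^{C\sqrt\theta})$, by (i) and \eqref{eq:dt}. We compare each first derivative of $u$ with a difference quotient of step $e^{-\theta/8}$, taken backwards in the case of $\partial_\theta$. This gives
\[
|\partial_\theta u|+|\nabla u|\lesssim R+e^{\theta/8}e^{-\theta/4}+e^{-\theta/8}e^{C\sqrt\theta}\lesssim R,
\]
and \eqref{eq:ubound} follows.

\smallskip
\textbf{Step 3.} Proof of (ii). Integrating \eqref{eq:Ray} along trajectories gives $|\Theta|\lesssim R+\lambda^2$. From \eqref{eq:simple} and \eqref{eq:ubound} we then get $|f|+|\Delta f|\lesssim R+\lambda^2$. By \eqref{eq:log} and $Y\lesssim Re^{CL}$, it follows that $\lambda\lesssim(R+\lambda^2)\ell$. The last term is absorbed, since $\lambda\ell\le\delta_1$.

\smallskip
\textbf{Step 4.} Proof of (iii). We have $N\kappa=\Theta+\cD u+O_2$. So \eqref{eq:Ray} gives
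\begin{equation}\label{eq:key}
\cD(u-\Theta)-N\kappa=-(\cD\Theta+\Theta)+O_2=(1+O_1)\varrho+O_2 .
\end{equation}
Moreover $\varrho=\nu+O(\lambda R+e^{-\theta/2})$. Define $E$ so that the left-hand side of \eqref{eq:key} is $\nu+E$. Then $|E|\lesssim\lambda R+\lambda^2\lesssim R^2\ell^2$, and \eqref{eq:Ric} follows from \eqref{eq:dens}.

Since $W\le e^{CL}\le e^{C\sqrt\theta}$, we have $\cD(Wm_\pm)=O(e^{-\theta/4})$. With Lemma \ref{le:initial}, this gives \eqref{eq:c}. Finally,
\[
\cD(e^IW)=-\nu e^IW=-\eps^2(c_+-c_-)e^I,
\]
which is \eqref{eq:W}.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:eff}}
Fix $s_1\in(s_0,s_*)$. Constants may now depend on $s_1$.

\smallskip
\textbf{Step 1.} Closing the bootstrap. Assume \eqref{eq:boot} and $R\le C_0\eps^2$ on a subinterval of $[\theta_1,s_1\eps^{-2}]$. Then $L'\lesssim C_0\eps^2L$, so $L$ is bounded and $\lambda=O(\eps^2)$, with constants depending on $C_0$. This strictly improves \eqref{eq:boot} for small $\eps$. Moreover $I=O(\eps^2)$, so that along each trajectory
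\begin{equation}\label{eq:lagr}
\frac{m_\pm}{\eps^2}=\frac{\mu_\pm^0(y_1)}{1-\eps^2\theta\,n^0(y_1)}+O(\eps).
\end{equation}
The main term is bounded independently of $C_0$. So $R\le\frac12C_0\eps^2$, if we choose $C_0$ large and then $\eps$ small. We have proved that
\begin{equation}\label{eq:unif}
X\lesssim\eps,\qquad Y\lesssim\eps^2,\qquad L\lesssim1\qquad\text{on }[\theta_1,s_1\eps^{-2}].
\end{equation}
With Lemma \ref{le:initial}, this gives $J\lesssim\eps^2$.

\smallskip
\textbf{Step 2.} The elliptic equations. By \eqref{eq:dens} and \eqref{eq:unif}, $\partial_\theta|\eta_j|^2=O(\eps^4)$ in $H^2$. So \eqref{eq:Ray} and \eqref{eq:u} give, with errors measured in $H^2$,
\[
(\partial_\theta+1)(\Theta+\tilde\varrho)=O(\eps^4),\qquad(\partial_\theta+1)\partial_\theta u-\Delta(u-G\tilde\varrho)=O(\eps^4).
\]
Also $\partial_\theta(u-G\tilde\varrho)=\partial_\theta u+O(\eps^4)$ in $H^4$. We apply the damped energy \eqref{eq:E}, with $N^2h$ replaced by the identity, to $U=\Delta(u-G\tilde\varrho)$ and $V=\Delta\partial_\theta u$. For $\theta\ge2\theta_1$ this shows that $u-G\tilde\varrho$, $\partial_\theta u$ and $\Theta+\tilde\varrho$ are all $O(\eps^4)$ in $H^2$. By \eqref{eq:simple},
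\begin{equation}\label{eq:ell}
\|u-G\tilde\varrho\|_{H^2}+\|f-G\tilde\varrho\|_{H^4}\lesssim\eps^4\qquad\text{for }\theta\ge2\theta_1 .
\end{equation}

\smallskip
\textbf{Step 3.} Convergence. For $0\le s\le s_1$, let
\[
(\mu_+^\eps,\mu_-^\eps)(s)=\eps^{-2}\big(|\eta_1|^2,|\eta_2|^2\big)\quad\text{evaluated at }\theta=\max(2\theta_1,s\eps^{-2}).
\]
These functions are bounded in $H^{k-2}$. By \eqref{eq:dens} and \eqref{eq:ell}, they solve \eqref{eq:agg} with an error $O(\eps)$ in $L^1([0,s_1];L^2)$. By Lemma \ref{le:initial}, their initial values are $\mu_\pm^0+O(\eps)$ in $L^2$.

Let $\mu$ and $\mu'$ be two such exact or approximate solutions, bounded in $H^4$. Up to the errors, their difference $\delta\mu$ satisfies
\[
\partial_s\delta\mu_\pm+\dv(\delta\mu_\pm\nabla Gn)=-\nabla\mu_\pm'\cdot\nabla G\delta n+\mu_\pm'\delta n .
\]
The right-hand side is $O(\|\delta\mu\|_{L^2})$ in $L^2$, and $\dv\nabla Gn=-n$ is bounded. By Gr\"onwall's lemma, $\mu^\eps$ converges in $C([0,s_1];L^2)$, at the rate $O(\eps)$, to a solution $\mu$ of \eqref{eq:agg}, and this solution is unique. Since $k$ and $s_1$ are arbitrary, $\mu$ has the stated regularity.

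By interpolation, $\mu^\eps-\mu=O(\eps^{1/2})$ in $L^\infty\cap H^1$. We finally use \eqref{eq:nf}, \eqref{eq:ell}, $B=1+O(\eps^2)$ and $\sigma=\theta+O(\eps^2)$ to obtain \eqref{eq:conv}. \qed

\begin{proof}[Proof of Corollary \ref{cor:fail}]
Proof of (i). We have $t^2|\psi|^2\ge(y^0)^2|\varrho|$. By \eqref{eq:conv}, it is enough to show that $A(s)=\sup_y(y^0)^2|n(s,y)|$ is unbounded on $[0,s_*)$. If $s_*<\infty$, then $\max n(s)=(s_*-s)^{-1}$. Otherwise $-1/s\le n\le0$, and $\int n$ is conserved. Splitting the integral at $y^0=r$ gives
\[
\|n^0\|_{L^1}\le2\pi r/s+2\pi A(s)/r .
\]
For large $s$ we take $r=s\|n^0\|_{L^1}/4\pi$, and get $A(s)\gtrsim s$.

Proof of (ii). We have
\begin{equation}\label{eq:rep}
\psi=\tau^{-1}\Lambda Be^{-i\beta e^\theta}\tilde\xi .
\end{equation}
The first derivatives of $B\,$ and $\tilde\xi$ are $O(\eps)$, while $e_j|_\sigma(e^\theta)=-v_j\Gamma N^{-1}e^\theta$. The boosts span the tangent plane of $\Hy$. So for $y$ in a compact set, \eqref{eq:ell} and Step 3 give
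\[
\sum_a|H_a\psi|\gtrsim|v||\xi|-C\eps\tau^{-1}\gtrsim\eps^3\big(|\nabla Gn|\,|n|^{1/2}-o(1)\big).
\]
For each $s$ we have $n(s)\not\equiv0$, and $\nabla Gn$ cannot vanish identically on the open set $\{n\ne0\}$. By compactness of $[0,s_0]$, the product $|\nabla Gn||n|^{1/2}$ is therefore bounded below on some ball of fixed radius, inside a fixed compact set. At time $t$, this ball corresponds to a region of area $\approx t^2$, on which $\eps^2\log\tau=\eps^2\log t+O(\eps^2)$. This proves (ii).
\end{proof}

\section{Proofs of Theorems \ref{thm:collapse} and \ref{thm:energy}}\label{S:inst}

\subsection{Proof of Theorem \ref{thm:collapse}}
Let $\mathcal M(\theta)=\max_y\nu(\theta,y)$, so that $\mathcal M(\theta_1)=\eps^2(s_*^{-1}+O(\eps))$. For a small constant $\delta_2$, we work on the maximal interval $[\theta_1,\theta_\eps]$ on which \eqref{eq:boot} holds together with
\begin{equation}\label{eq:boot2}
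R\ell^2\le\delta_2,\qquad|I|\le\tfrac1{10}\ \text{ on all trajectories},\qquad\mathcal M\le2r_\eps .
\end{equation}
We show that it can only end with $\mathcal M=2r_\eps$.

\smallskip
\textbf{Step 1.} The signed density controls the amplitude. We apply \eqref{eq:W} on a trajectory with $n^0(y_1)=1/s_*$. Since $W>0$, we find $\eps^2\theta\le1.15\,s_*$.

If $n^0(y_1)\le1/(2s_*)$, then \eqref{eq:W} gives
\[
W\ge e^{-1/10}\big(1-0.58\,e^{1/10}\big)\ge\tfrac14,
\]
and hence $m_\pm\lesssim\eps^2$. On the other trajectories, \eqref{eq:c} gives $c_++c_-\lesssim c_+-c_-$, and hence $m_++m_-\lesssim\nu$. Therefore
\[
R(\theta)\approx\bar{\mathcal M}(\theta):=\sup_{[\theta_1,\theta]}\mathcal M .
\]

\smallskip
\textbf{Step 2.} Growth of the maximum. The function $\mathcal M$ is locally Lipschitz. Using \eqref{eq:Ric} at a maximum point of $\nu$, we get, for almost every $\theta$ with $\mathcal M\ge\frac12\bar{\mathcal M}$,
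\[
\mathcal M'\ge\mathcal M^2-C\delta_2\bar{\mathcal M}\mathcal M-Ce^{-\theta/2}\ge\tfrac12\mathcal M^2,
\]
provided $\delta_2$ is small. By continuity, $\mathcal M$ is increasing on the whole interval, and
\begin{equation}\label{eq:M}
\mathcal M'\ge\tfrac12\mathcal M^2,\qquad R\approx\mathcal M .
\end{equation}
It follows that
\[
\int_{\theta_1}^\theta R\lesssim1+\log(R/\eps^2),\qquad\int_{\theta_1}^\theta R^2\lesssim R .
\]

\smallskip
\textbf{Step 3.} Closing the bootstrap. First, $|I|\lesssim R\ell^2\le\delta_2$. This improves the bound on $I$ if $\delta_2$ is small, and we now fix $\delta_2$.

For equivariant data, $R+\lambda\lesssim c_0$ and $L\lesssim|\log\eps|$. For general data, $L'\lesssim RL$. So there is $C_1$, independent of $c_0$, such that
\[
L\lesssim(R/\eps^2)^{C_1}\lesssim\eps^{-C_1c_0},\qquad R+\lambda\ell\lesssim R\ell^2\lesssim\eps^{2-(1+2C_1)c_0}.
\]
In both cases, if $c_0$ is small, the bounds on $R+\lambda\ell$ and $R\ell^2$ are strictly improved, and $L\lesssim\eps^{-1/2}$. This improves $L\le\theta^{1/2}$ for $\theta\ge\frac12s_*\eps^{-2}$. For earlier times, \eqref{eq:unif} does so. The bound $\theta\le\eps^{-4}$ is improved by Step 1.

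\smallskip
\textbf{Step 4.} Conclusion. We have shown that $\mathcal M(\theta_\eps)=2r_\eps$. At a maximum point, $\varrho=\nu+O(\lambda R+e^{-\theta/2})\ge r_\eps$. Hence $\log\tau_\eps\le\theta_\eps+1$.

Let $s_0<s_*$. For small $\eps$ we have $\theta_\eps>s_0\eps^{-2}$, and \eqref{eq:lagr} gives
\[
\frac{\eps^2}{\mathcal M(s_0\eps^{-2})}=s_*-s_0+O(\eps).
\]
Since $(1/\mathcal M)'\le-\frac12$, we get $\eps^2\theta_\eps\le s_0+2(s_*-s_0)+O(\eps)$. On the other hand, $\eps^2\log\tau_\eps\ge s_0$ by Theorem \ref{thm:eff}. We conclude by letting $\eps\to0$ and then $s_0\to s_*$. \qed

\subsection{Proof of Theorem \ref{thm:energy}}
The data are equivariant, so $\ell=1$, and $\omega=\eps^2\theta_1$. For a small constant $\delta\le\frac13$, we put
\[
\bar\theta=\delta\log T\le\delta\eps^{-4},\qquad s=\eps^2\bar\theta,\qquad\mathcal N=\sup_{2\le t\le T}\|\psi(t)\|_{H^{1/2}_x}.
\]
We have to prove that $\mathcal N^2\gtrsim\eps^2s$. Since $\mathcal N\gtrsim\eps$, we may assume that $s$ is large.

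\smallskip
\textbf{Step 1.} Control up to $\bar\theta$. By Remark \ref{rem:ex}, $n^0=-|a|^2/y^0$. Since $\widehat g$ decays rapidly, $|a|\lesssim1/y^0$, and so $n^0\le-c|a|^3$. Then \eqref{eq:c} gives, on all trajectories,
\[
c_+-c_-\le-c|a|^3+C\big(\omega|a|+\omega^2\big)\lesssim\omega^{3/2}=\eps^3|\log\eps|^3 .
\]
Assume \eqref{eq:boot} and $R\le C_0\eps^2$ on a subinterval of $[\theta_1,\bar\theta]$. Then
\[
\lambda\lesssim C_0\eps^2,\qquad|I|\lesssim C_0^2\delta,\qquad L-1\lesssim C_0\eps^2\theta\le C_0\delta^{1/2}\theta^{1/2}.
\]
If $\delta$ is small in terms of $C_0$, then \eqref{eq:boot} is strictly improved and $|I|\le\frac1{10}$. Since $\eps^2\bar\theta\,\omega^{3/2}\to0$, formula \eqref{eq:W} gives $W\ge\frac12$. Hence $R\le C\eps^2$, with $C$ independent of $C_0$. We choose $C_0=2C$ and then fix $\delta$. All these bounds now hold on $[\theta_1,\bar\theta]$.

\smallskip
\textbf{Step 2.} A fixed fraction of the charge reaches high speed. Choose a closed ball $\mathcal B\subset\Hy$ on which $n^0<0$. Consider the trajectories starting in $\mathcal B$, at times $\theta\in[\bar\theta-2,\bar\theta-1]$. On them $c_-\approx c_--c_+\approx1$ and $W\approx s$. By \eqref{eq:nf}, it follows that
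\begin{equation}\label{eq:gap}
\big(|\xi_2|-|\xi_1|\big)^2\gtrsim\eps^2/s .
\end{equation}
Next, $\dv w=N\kappa+O_2$. By \eqref{eq:key}, the Jacobian of the flow of $\cD$ is
\[
\exp\int_{\theta_1}^\theta\dv w\approx W\approx s .
\]
So the image of $\mathcal B$ has area $\gtrsim s$, whereas $\{y^0\le r\}$ has area less than $2\pi r$. For a small $c>0$, let $\mathcal U$ be the set of points $(\theta,y)$ of these trajectories with $\theta\in[\bar\theta-2,\bar\theta-1]$ and $y^0\ge cs$. Then
\begin{equation}\label{eq:U}
\int_{\mathcal U}\dd\theta\dd y\gtrsim s .
\end{equation}

\smallskip
\textbf{Step 3.} Lower bound on differences. Let $\mathcal U_j=\mathcal U\cap\{2^j\le y^0<2^{j+1}\}$. On this set $\tau\approx e^{\bar\theta}$, $t\approx2^je^{\bar\theta}$ and $t\le\tau^2\le T$.

The future unit normal to the leaves is $(U^0,\mathbf U)=\Gamma(y+v_ie_iy)$, and the eikonal equation gives $\nabla_xe^\theta=-(1-\phi)\mathbf U$. Since $v$ is small and $y^0$ is large, $|\nabla_xe^\theta|\approx2^j$ on $\mathcal U_j$.

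Let $\mathbf b_1=(c'2^{-j},0)$ and $\mathbf b_2=(0,c'2^{-j})$, where $c'$ is a small constant. In the coordinates $(\theta,y)$, the segment from $(t,x)$ to $(t,x+\mathbf b_a)$ has length $O(\tau^{-1})$. The first derivatives of $B$ and $\tilde\xi$ are $O(e^{C\sqrt\theta})$, and $\Lambda^{-1}e_i\Lambda$ is constant. Hence \eqref{eq:rep} gives
\[
\psi(t,x+\mathbf b_a)-\psi(t,x)=\tau^{-1}\Lambda B\Big[\big(e^{-i\beta\vartheta_a}-1\big)\xi+O(e^{-\theta/2})\Big],
\]
where $\vartheta_a=\mathbf b_a\cdot\nabla_xe^\theta+o(1)$ is the increment of $e^\theta$. For at least one value of $a$, we have $|e^{i\vartheta_a}-1|\gtrsim1$.

For $Q\in SU(1,1)$, the matrix $Q^*Q$ has determinant one and equal diagonal entries. So for all $\zeta\in\mathbb C^2$,
\[
|Q\zeta|^2\ge\tfrac12\operatorname{tr}(Q^*Q)\,\big(|\zeta_2|-|\zeta_1|\big)^2 .
\]
We take $Q=\Lambda B$, for which $\operatorname{tr}(Q^*Q)\approx y^0$. With \eqref{eq:gap}, we obtain
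\[
\sum_{a=1,2}|\psi(t,x+\mathbf b_a)-\psi(t,x)|^2\gtrsim\frac{2^j}{\tau^2}\,\frac{\eps^2}s\qquad\text{on }\mathcal U_j .
\]

\smallskip
\textbf{Step 4.} Conclusion. We integrate the last inequality over $\mathcal U_j$, with $\mathrm dt\,\mathrm dx\approx\tau^3\,\mathrm d\theta\,\mathrm dy$. At each fixed time $t\le T$, the integral in $x$ of the left-hand side is $O(2^{-j}\mathcal N^2)$. The time $t$ ranges over an interval of length $O(2^je^{\bar\theta})$. Therefore
\[
\frac{\eps^2}s\int_{\mathcal U_j}\dd\theta\dd y\lesssim2^{-j}\mathcal N^2 .
\]
Summing over $2^{j+1}\ge cs$ and using \eqref{eq:U}, we get $\eps^2\lesssim\mathcal N^2/s$. Thus $\mathcal N^2\gtrsim\eps^2s=\delta\eps^4\log T$, and the proof of Theorem \ref{thm:energy} is complete. \qed

\end{document}
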